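\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\mv}{\mathrm{mv}}

\title{Polynomial-Size Circuits for Matrix Identities and\\
Lower Bounds for Noncommutative Identity Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k$ we construct a nonzero polynomial in two noncommuting
variables that vanishes on all $k\times k$ matrices and has a circuit
with only $O(k^2)$ gates. The classical matrix identities give circuits
of size $2^{O(k)}$. It follows that every black-box identity test for
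noncommutative circuits of size $s$, deterministic or randomized, must
use matrices of dimension $\Omega(\sqrt{s})$. To our knowledge, the
previous lower bound was $\Omega(\log s)$.

This identity has exponential degree. We also construct identities
whose circuit size and degree are both $2^{O(\sqrt{k\log\log k})}$.
Hence logarithmic dimension is not enough even for circuits of
polynomial degree.

Finally, we show that the repetition of variables in these circuits
cannot be avoided. A nonzero polynomial of degree $d\ge2$ with a
\emph{multilinear} circuit of size $s$ is nonzero on matrices of
dimension $O(\log s\log d)$. All the results hold over every field.
\end{abstract}

\section{Introduction}

In noncommutative polynomial identity testing we are given a circuit of
size $s$ that computes a polynomial $f\in\F\{x_1,\ldots,x_n\}$ in
noncommuting variables, and we must decide whether $f$ is zero. A
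\emph{black-box} test does not see the circuit. It chooses matrices for
the variables and receives the value of $f$. The basic parameter of such
a test is the dimension of these matrices. A nonzero polynomial that
vanishes on all $k\times k$ matrices is called an \emph{identity} of
$M_k$, and no test of dimension $k$ can tell it from zero. Thus the
dimension needed for testing is governed by the following question:
\emph{how small can a circuit for an identity of $M_k$ be?}

By the Amitsur--Levitzki theorem \cite{AL50}, the least degree of an
identity of $M_k$ is $2k$, and it is attained by the standard polynomial
$\sum_{\sigma\in S_{2k}}\mathrm{sgn}(\sigma)x_{\sigma(1)}\cdots
x_{\sigma(2k)}$. Bogdanov and Wee \cite{BW05} used this to test circuits
of polynomial degree in randomized polynomial time. A circuit of size
$s$ can have degree $2^{\Omega(s)}$, so in general their test needs
exponential dimension. In the other direction, the standard polynomial
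has a circuit of size $2^{O(k)}$, which shows that dimension
$\Omega(\log s)$ is necessary. We know of no earlier construction of
identities with circuits of size $2^{o(k)}$.

The evidence from restricted models has pointed to the lower end of this
range. Arvind, Mukhopadhyay and Srinivasan \cite{AMS08} introduced
automata as a source of matrix substitutions and used them to test
sparse polynomials. Building on this, Arvind, Joglekar, Mukhopadhyay and
Raja \cite{AJMR19} showed that dimension $O(\log t)$ suffices for
polynomials with $t$ monomials. Lakhani and Saxena \cite{LS26} showed
that dimension polylogarithmic in $s$ suffices for homogeneous circuits
of constant depth. For algebraic branching programs, Bogdanov and Wee
conjectured that identities of $M_k$ require size exponential in $k$.
Branching programs now also have explicit hitting sets of polynomial
size \cite{OAI26,BLM26}, and exponential lower bounds are known for
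general noncommutative circuits computing the determinant \cite{Raz26}.
It is therefore natural to expect that all matrix identities are
exponentially hard for circuits.

Our main result is that this expectation is false: \emph{$M_k$ has an
identity with a circuit of size $O(k^2)$} (Theorem~\ref{main}). This
raises the lower bound on the dimension of black-box tests from
$\Omega(\log s)$ to $\Omega(\sqrt s)$. The bounds of \cite{AJMR19,LS26}
therefore have no analogue for general circuits, and polynomial
dimension is the most one can hope for.

The construction is short. The usual way to turn a linear dependence
among matrices into an identity is to write an alternating sum over all
their orderings, which resembles expanding a determinant. We use
Gaussian elimination instead, with a commutator as the elimination step.
Its ingredients are classical. Identities are commonly derived from the
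Cayley--Hamilton theorem (see \cite{GZ05}), and taking commutators with
one generator at a time is familiar from Lazard elimination in free Lie
algebras (see \cite{Reu93}). What is new is the consequence for circuit
size.

The identity has degree $2^{k+1}-1$, so one may ask whether logarithmic
dimension suffices in the polynomial-degree setting of \cite{BW05}. It
does not. By eliminating many pivots at once we obtain identities with
size and degree $2^{O(\sqrt{k\log\log k})}$ (Theorem~\ref{lowdeg}).
Hence circuits of size and degree at most $s$ require dimension
$\Omega(\log^2 s/\log\log\log s)$.

We then turn to multilinear circuits, where the answer is different.
Every nonzero polynomial of degree $d\ge 2$ with a multilinear circuit
of size $s$ is detected by an automaton with $O(\log s\log d)$ states
(Theorem~\ref{multi}). So multilinear circuits for identities of $M_k$
have size $2^{\Omega(\sqrt k)}$.

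We do not settle whether dimension polynomial in $s$ \emph{suffices} for
general circuits, which is the question raised in \cite{BW05,AJMR19}.
Nor do our constructions refute the conjecture of Bogdanov and Wee for
branching programs, since they depend on reusing the values of gates.

\section{Polynomial-Size Circuits for Matrix Identities}\label{sec:main}

We begin with an informal description. Let $X,Y$ be $k\times k$
matrices. The $k+1$ matrices $Y,XY,\ldots,X^kY$ are linearly dependent,
although the words $y,xy,\ldots,x^ky$ are linearly independent. Take the
first member $P$ of the list as a pivot, and replace each later member
$B$ by $PB-BP$. This map is linear and kills $P$, so the shorter list of
matrices is still dependent. The shorter list of polynomials is still
independent. After $k$ rounds one member is left, and it is zero as a
matrix and nonzero as a polynomial.

\subsection{Preliminaries}

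A circuit has input gates labelled by variables or scalars, sum gates
computing $\alpha g+\beta h$ for scalars $\alpha,\beta$, and product
gates computing the ordered product $gh$. Its size is the number of
gates, including inputs. Logarithms are to base two.

In this section and the next we work in $\F\{x,y\}$ and write
$a_j=x^jy$ for $j\ge0$. For $e\geq 1$, we say that a polynomial has
\emph{type} $e$ if each of its monomials ends in $y$ and contains
exactly $e$ occurrences of $y$. The $a_j$ are linearly independent and
have type $1$.

\begin{lemma}\label{products}
Let $g_1,\ldots,g_t$ be linearly independent polynomials of type $e$.
Then the $t^r$ products $g_{i_1}\cdots g_{i_r}$ are linearly independent
and have type $re$.
\end{lemma}

\begin{proof}
A word of type $re$ is a concatenation of $r$ words of type $e$ in
exactly one way: it must be cut after every $e$-th occurrence of $y$.
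Let $U_e$ be the space of polynomials of type $e$. Then multiplication
$U_e^{\otimes r}\to U_{re}$ maps distinct basis tensors to distinct
words, so it is injective. The tensors
$g_{i_1}\otimes\cdots\otimes g_{i_r}$ are linearly independent, and
hence so are their images.
\end{proof}

\begin{lemma}\label{CH}
Let $X,Y$ be square matrices of dimension at most $k$ over a commutative
ring $R$ with unity. Then every $X^jY$ is an $R$-linear combination of
$Y,XY,\ldots,X^{k-1}Y$.
\end{lemma}

\begin{proof}
By the Cayley--Hamilton theorem, $X$ satisfies a monic polynomial of
degree at most $k$. Reduce $X^j$ modulo this polynomial and multiply by
$Y$.
\end{proof}

\subsection{The construction}

Algorithm~1 describes the circuit. We denote its output $p_{k,k}$ by
$f_k$. For example, with $[g,h]=gh-hg$, we have $f_1=[y,xy]$ and
$f_2=[[y,xy],[y,x^2y]]$.

\begin{algorithm}
\caption{The elimination circuit}
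\begin{algorithmic}[1]
\State $p_{0,0}\leftarrow y$
\For{$j=1,\ldots,k$}
  \State $p_{0,j}\leftarrow x\,p_{0,j-1}$ \Comment{$p_{0,j}=a_j$}
\EndFor
\For{$h=0,\ldots,k-1$}
  \For{$j=h+1,\ldots,k$}
    \State $p_{h+1,j}\leftarrow p_{h,h}\,p_{h,j}-p_{h,j}\,p_{h,h}$
    \Comment{$p_{h,h}$ is the pivot}
  \EndFor
\EndFor
\State \textbf{Output} $p_{k,k}$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{nonzero}
For $0\le h\le k$, the polynomials $p_{h,h},\ldots,p_{h,k}$ are linearly
independent and have type $2^h$. In particular, $f_k\neq0$.
\end{lemma}

\begin{proof}
This is clear for $h=0$. Assume it for some $h<k$. By
Lemma~\ref{products}, the products $p_{h,i}p_{h,j}$ with $h\le i,j\le k$
are linearly independent and have type $2^{h+1}$. Each $p_{h+1,j}$ is
the difference of two distinct products from this list, and different
values of $j$ use disjoint pairs of products. Hence the $p_{h+1,j}$ are
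linearly independent.
\end{proof}

\begin{lemma}\label{vanish}
Let $X,Y$ be square matrices of dimension at most $k$ over a commutative
ring $R$ with unity. Then $f_k(X,Y)=0$.
\end{lemma}

\begin{proof}
Put $P_{h,j}=p_{h,j}(X,Y)$. Define $R$-linear maps on matrices by
\[
L_0(B)=B,\qquad L_{h+1}(B)=P_{h,h}L_h(B)-L_h(B)P_{h,h}.
\]
By construction, $P_{h,j}=L_h(X^jY)$ for $h\le j\le k$.

We claim that $L_h(X^jY)=0$ whenever $j<h$. This is vacuous for $h=0$.
Assume it for $h$. If $j<h$, then $L_h(X^jY)=0$, and so
$L_{h+1}(X^jY)=0$. If $j=h$, then $L_{h+1}(X^hY)=[P_{h,h},P_{h,h}]=0$.
This proves the claim.

Thus $L_k$ kills $Y,XY,\ldots,X^{k-1}Y$. By Lemma~\ref{CH} it also kills
$X^kY$. Therefore $f_k(X,Y)=L_k(X^kY)=0$.
\end{proof}

The circuit has two inputs, $k$ products that form the $a_j$, and
$k(k+1)/2$ commutators of three gates each. Its size is therefore
$(3k^2+5k+4)/2\le\frac32(k+1)^2$. By induction on $h$, the polynomial
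$p_{h,j}$ is homogeneous of degree $2^{h+1}-1+j-h$. Together with
Lemmas~\ref{nonzero} and~\ref{vanish}, this gives our main result.

\begin{theorem}\label{main}
Let $\F$ be any field and let $k\ge1$. The polynomial
$f_k\in\F\{x,y\}$ is nonzero and homogeneous of degree $2^{k+1}-1$, and
it has a circuit of size at most $\frac32(k+1)^2$. It vanishes on all
matrices of dimension at most $k$ over every commutative $\F$-algebra.
\end{theorem}

\subsection{The lower bound for black-box tests}

\begin{corollary}\label{bb}
Let $s\geq 6$. Every black-box identity test for noncommutative circuits
of size at most $s$ must query matrices of dimension greater than
$\sqrt{2s/3}-1$. This holds for randomized adaptive tests with error
less than $1/2$, with no limit on running time or on the number of
queries, and with matrix entries from any commutative $\F$-algebra.
\end{corollary}

\begin{proof}
Take $k=\lfloor\sqrt{2s/3}\rfloor-1$. Both $0$ and $f_k$ have circuits
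of size at most $s$, and they give the same answer to every query of
dimension at most $k$. A test that makes only such queries has the same
output distribution on both. It therefore errs on one of them with
probability at least $1/2$.
\end{proof}

\begin{remark}\rm
The proof of Lemma~\ref{vanish} uses only that $X^k$ is a linear
combination of lower powers of $X$. So $f_k$ also vanishes on every
associative unital algebra of dimension at most $k$. Moreover, $f_k$ has
integer coefficients and is nonzero over every field. Reducing modulo a
maximal ideal shows that it is nonzero over every nonzero commutative
ring with unity. Thus Corollary~\ref{bb} also covers the finite
coefficient rings considered in \cite{AMS08}.
\end{remark}

\begin{remark}\rm
A polynomial lower bound holds already for the $+$-regular circuits
studied in \cite{AJMR19,BR24}, when their depth is unrestricted. Run the
elimination on distinct variables $z_0,\ldots,z_{k^2}$ in place of the
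$a_j$. The circuit has size $O(k^4)$, and its sum gates form layers in
which all gates have the same degree. Its output is nonzero by the proof
of Lemma~\ref{nonzero}, with degree in place of type. Among $k^2+1$
matrices of dimension $k$ over a field, some $Z_t$ lies in the span of
the earlier ones. Then $P_{t,t}=L_t(Z_t)=0$, and so all later pivots and
the output vanish. Hence dimension $\Omega(s^{1/4})$ is necessary for
this class.
\end{remark}

\section{Identities of Polynomial Degree}\label{sec:lowdeg}

Each round of Algorithm~1 removes one pivot and doubles the degree. We
now give a round that removes $(r-1)m$ pivots and multiplies the number
of occurrences of $y$ by $r$. The linear maps $L_h$ are replaced by
alternating maps with $m$ arguments.

Let $A$ be an associative algebra over a commutative ring. Recall that a
multilinear map is \emph{alternating} if it vanishes whenever two
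arguments are equal. For alternating maps $\alpha:A^p\to A$ and
$\beta:A^m\to A$, put
\begin{equation}\label{wedge}
(\alpha\wedge\beta)(b_1,\ldots,b_{p+m})
=\sum_{|J|=m}\epsilon(J)\,\alpha(b_{\bar J})\,\beta(b_J).
\end{equation}
Here $J$ ranges over subsets of $\{1,\ldots,p+m\}$, $\bar J$ is its
complement, and $b_J$ lists the $b_j$ with $j\in J$ in increasing order
of $j$. The sign $\epsilon(J)$ is that of the permutation which lists
$\bar J$ and then $J$.

The map $\alpha\wedge\beta$ is again alternating. Indeed, it suffices to
consider $b_i=b_{i+1}$. The terms that put $i$ and $i+1$ on the same
side vanish, and the other terms cancel in pairs.

Write $\beta^{\wedge1}=\beta$ and
$\beta^{\wedge(j+1)}=\beta^{\wedge j}\wedge\beta$. Then
\begin{equation}\label{power}
\beta^{\wedge r}(b_1,\ldots,b_{rm})
=\sum_{(J_1,\ldots,J_r)}\pm\,\beta(b_{J_1})\cdots\beta(b_{J_r}),
\end{equation}
with one term for each ordered partition of $\{1,\ldots,rm\}$ into sets
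of size $m$.

Fix $m\ge1$ and $r\ge2$, and set
\[
q=(r-1)m,\qquad H=\lceil k/q\rceil,\qquad n=Hq+m.
\]
Given $x,y\in A$, and with $a_j=x^jy$ as before, define alternating maps
$W_h:A^m\to A$ by $W_0=\mathrm{id}^{\wedge m}$ and
\[
W_{h+1}(b_1,\ldots,b_m)
=W_h^{\wedge r}(a_{hq},\ldots,a_{(h+1)q-1},b_1,\ldots,b_m).
\]
Taking $A=\F\{x,y\}$, we define
\[
g=W_H(a_{Hq},\ldots,a_{n-1}).
\]
These formulas commute with substituting matrices for $x$ and $y$. For
$m=1$ and $r=2$ we recover $f_k$. For $m=1$ and $r=k+1$ we recover the
classical identity given by the standard polynomial in
$y,xy,\ldots,x^ky$.

\begin{lemma}\label{vanish2}
The polynomial $g$ vanishes on all matrices of dimension at most $k$
over every commutative $\F$-algebra.
\end{lemma}

\begin{proof}
Let $A$ be such a matrix algebra, and let $x,y\in A$. We show by
induction on $h$ that $W_h$ vanishes whenever one of its arguments lies
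in the span of the $a_j$ with $j<hq$. This is trivial for $h=0$.

For $W_{h+1}$, by linearity we may assume that the argument is $a_j$
with $j<(h+1)q$. If $j\ge hq$, then the alternating map
$W_h^{\wedge r}$ receives $a_j$ twice, and its value is zero. If $j<hq$,
then in every term of (\ref{power}) some factor $W_h$ receives $a_j$.
That factor is zero by the induction hypothesis.

Since $Hq\ge k$, Lemma~\ref{CH} puts $a_{Hq}$ in the span of the $a_j$
with $j<Hq$. Hence $g(x,y)=0$.
\end{proof}

\begin{lemma}\label{nonzero2}
Let $0\le h\le H$. The polynomials $W_h(a_I)$, where $I$ ranges over the
$m$-subsets of $\{hq,\ldots,n-1\}$, are linearly independent and have
type $mr^h$. In particular, $g\ne0$.
\end{lemma}

\begin{proof}
The polynomial $W_0(a_I)$ is a signed sum of the products of the $a_i$,
$i\in I$, in all orders. These are distinct words of type $m$, and
different sets $I$ give different words. This proves the case $h=0$.

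Assume the claim for some $h<H$, and let $P=\{hq,\ldots,(h+1)q-1\}$. By
Lemma~\ref{products}, the products $W_h(a_{J_1})\cdots W_h(a_{J_r})$,
with each $J_i$ an $m$-subset of $\{hq,\ldots,n-1\}$, are linearly
independent and have type $mr^{h+1}$. Let $I$ be an $m$-subset of
$\{(h+1)q,\ldots,n-1\}$. By (\ref{power}), $W_{h+1}(a_I)$ is a sum, with
coefficients $\pm1$, of those products for which $(J_1,\ldots,J_r)$
partitions $P\cup I$. These sets of products are nonempty, and they are
disjoint for different $I$. The claim follows for $h+1$.
\end{proof}

\begin{lemma}\label{size2}
The polynomial $g$ has degree at most $nmr^H$, and it has a circuit of
size at most $n+1+2(H+1)\,n^m3^{rm}$.
\end{lemma}

\begin{proof}
Every monomial of $g$ is a product of $mr^H$ words $a_j$, each of degree
at most $n$. This gives the degree bound.

The variables and the words $a_0,\ldots,a_{n-1}$ take $n+1$ gates. For
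each $h\le H$ we compute the at most $n^m$ polynomials $W_h(a_I)$ of
Lemma~\ref{nonzero2}. To obtain $W_{h+1}(a_I)$, we compute
$W_h^{\wedge j}(a_T)$ for all $T\subseteq P\cup I$ of size $jm$, for
$j=2,\ldots,r$, using (\ref{wedge}). This needs at most one product and
one sum for each pair $J\subseteq T\subseteq P\cup I$. Since
$|P\cup I|=rm$, there are at most $3^{rm}$ such pairs. In the same way,
$W_0(a_I)$ takes at most $2\cdot3^m$ gates.
\end{proof}

It remains to choose the parameters. Let $k\ge16$ and
$\lambda=\sqrt{k\log\log k}$, so that $\log k\le\lambda\le k$. Take
\[
r=\lceil\log k\rceil,\qquad m=\lceil\lambda/\log k\rceil.
\]
Then $m\le2\lambda/\log k$, $rm\le4\lambda$ and $q\ge\lambda/2$. It
follows that $n\le k+rm\le5k$ and $H\le3k/\lambda$. Consequently
\[
m\log n=O(\lambda),\qquad
H\log r\le\frac{6k\log\log k}{\lambda}=6\lambda.
\]
Both bounds in Lemma~\ref{size2} are now $2^{O(\lambda)}$, and we obtain
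the following.

\begin{theorem}\label{lowdeg}
Over every field, $M_k$ has an identity in two variables whose degree
and circuit size are both $2^{O(\sqrt{k\log\log k})}$.
\end{theorem}

\begin{corollary}
Every black-box identity test for noncommutative circuits of size and
degree at most $s$ must query matrices of dimension
$\Omega(\log^2s/\log\log\log s)$.
\end{corollary}

\begin{proof}
Take $k=\lfloor c\log^2s/\log\log\log s\rfloor$ for a small enough
constant $c>0$. For large $s$, the identity of Theorem~\ref{lowdeg} has
size and degree at most $s$. Now argue as in Corollary~\ref{bb}.
\end{proof}

\section{Identity Testing for Multilinear Circuits}\label{sec:multi}

For a gate $g$, let $V_g$ be the set of variables that label inputs
below $g$. A circuit is \emph{multilinear} if $V_g\cap V_h=\emptyset$
for every product gate $gh$. In this section we show that such circuits
can be tested in dimension $O(\log s\log d)$.

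As in \cite{AMS08,AJMR19}, the test matrices are the transition matrices
of an automaton. We view a monomial as the bijection that sends each
letter to the next one. An automaton with one transition per variable is
then a colouring of the domain and range of these bijections. We show
that $O(\log s)$ colours dispose of half of the domain, and we recurse
on the rest. The halving step is in the spirit of the encoding arguments
in \cite{ALWZ21,PP24}.

\subsection{Monomials as bijections}

\begin{definition}
A family $\cS$ of bijections $A\to A'$ is \emph{$T$-structured} if there
is a set $\cB$ of at most $T$ pairs of sets with the following property.
For each $\pi\in\cS$ there is a rooted tree, with nodes labelled by
subsets of $A$, such that:
\begin{itemize}
\item[(1)] every label $R$ satisfies $(R,\pi(R))\in\cB$;
\item[(2)] the root has label $A$, and each leaf has a label of size at
most one;
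\item[(3)] each internal node has at most three children, and its label
is the disjoint union of their labels.
\end{itemize}
\end{definition}

This property passes to subfamilies. It also passes to restrictions. If
$A_1\subseteq A$ and $A_1'\subseteq A'$, then the maps $\pi|_{A_1}$ with
$\pi\in\cS$ and $\pi(A_1)=A_1'$ form a $T$-structured family. To see
this, intersect all labels with $A_1$, and replace each $(R,C)\in\cB$ by
$(R\cap A_1,C\cap A_1')$.

Let $w=x_{i_1}\cdots x_{i_e}$ be a word that contains each of
$x_1,\ldots,x_e$ exactly once. We associate with $w$ the permutation
$\pi_w$ of $\{0,1,\ldots,e\}$ given by the cycle
$(0\;i_1\;\cdots\;i_e)$. Distinct words give distinct permutations.

\begin{lemma}\label{structure}
Suppose that $f$ has a multilinear circuit of size $s$ in the variables
$x_1,\ldots,x_e$, where $e\geq1$, and that every monomial of $f$
contains all these variables. Then the permutations $\pi_w$, for the
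monomials $w$ of $f$, form an $(s+5)e^2$-structured family.
\end{lemma}

\begin{proof}
Let $w$ be a nonempty monomial of a gate $g$ that contains every
variable in $V_g$. We claim that $w$ has a binary parse tree in which
the set of letters of each subword is $V_h$ for some gate $h$. This is
clear at an input. If $g$ is a sum gate, then $w$ is a monomial of a
child $h$, and necessarily $V_h=V_g$. If $g=hh'$, then $w=uu'$ for
monomials $u$ of $h$ and $u'$ of $h'$. Since $V_h$ and $V_{h'}$ are
disjoint, $u$ and $u'$ contain all of $V_h$ and $V_{h'}$ respectively.
We join their parse trees, omitting an empty word. The claim follows by
induction, and it applies to every monomial $w$ of $f$.

Identify letters with their indices. Consider a subword in the parse
tree of $w$, with letter set $U$, first letter $i$ and last letter $j$.
Give it the label $R=U\setminus\{j\}$. Then
$\pi_w(R)=U\setminus\{i\}$. Over all monomials $w$, at most $se^2$ pairs
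$(R,\pi_w(R))$ arise in this way.

At each internal node add a third child, labelled by the singleton
containing the last letter of the left subword. Finally add a new root
with label $\{0,\ldots,e\}$. Its children are the old root, $\{0\}$, and
the singleton containing the last letter of $w$. The new nodes
contribute at most $(e+1)^2+1\le5e^2$ further pairs.
\end{proof}

\subsection{Colouring half of the domain}

For $T\geq1$, put $L=\lceil4\log(T+1)\rceil$ and $\kappa=102L$. We write
$[\kappa]=\{1,\ldots,\kappa\}$.

\begin{lemma}\label{halving}
Let $\cS$ be a nonempty $T$-structured family of bijections $A\to A'$,
where $a=|A|\ge1$. Then there are $\tau\in\cS$, a set $A_1\subseteq A$
with $|A_1|<a/2$, and colourings
\[
\chi:A\setminus A_1\to[\kappa],\qquad
\chi':A'\setminus\tau(A_1)\to[\kappa]
\]
with the following property. The map $\tau$ is the only $\pi\in\cS$ that
agrees with $\tau$ on $A_1$ and satisfies $\chi'(\pi(i))=\chi(i)$ for
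all $i\in A\setminus A_1$.
\end{lemma}

\begin{proof}
Use one member of $\cS$ to identify $A'$ with $A$, so that $\cS$ is a
family of permutations containing the identity. Let $\mv(\pi)$ be the
number of points moved by $\pi$.

We first cut each $\pi\in\cS$ into small pieces, using its tree.
Initially all points of $A$ are uncovered. While some label contains at
least $L$ uncovered points, choose a lowest node with this property. Its
uncovered points form a new piece, and they become covered. The chosen
node is not a leaf, and each of its children has fewer than $L$
uncovered points. So the piece has fewer than $3L$ points. The process
stops after at most $a/L$ steps. The fewer than $L$ remaining points
form a last piece.

Record the list of pairs $(R,\pi(R))\in\cB$ at the chosen nodes. This
list determines each piece and its image under $\pi$, by taking set
differences. The number of possible lists is at most
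\[
(T+1)^{a/L}\le2^{a/4}.
\]
Each list that occurs defines a directed graph on $A$, with an arc from
every point of a piece to every point of the image of that piece. Its
out-degrees are at most $\ell=3L$. It therefore has at most
$a\ell^{j-1}$ directed cycles of length $j$. A permutation $\pi$ with
this list is determined by its cycles of length at least two, and all of
these are cycles of the graph.

Now choose $\chi:A\to[\kappa]$ uniformly at random. Say that $\pi$
\emph{survives} if $\chi(\pi(i))=\chi(i)$ for all $i$. This has
probability $\prod_Z\kappa^{1-|Z|}$, where $Z$ ranges over the cycles of
$\pi$ of length at least two. Summing over the permutations with a fixed
list, we get
\[
\sum_\pi 2^{\mv(\pi)}\Pr[\pi\text{ survives}]
\le\prod_Z\bigl(1+2^{|Z|}\kappa^{1-|Z|}\bigr)
\le\exp\Bigl(2a\sum_{j\ge1}(2\ell/\kappa)^j\Bigr)=\exp(a/8).
\]
Here $Z$ ranges over the cycles of the graph of length at least two, and
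we used $2\ell/\kappa=1/17$. Summing over all lists, the expectation of
$\sum_{\pi\text{ survives}}2^{\mv(\pi)}$ is at most
$2^{a/4}\exp(a/8)<2^{a/2}$. Fix a colouring $\chi$ for which this sum is
less than $2^{a/2}$. Then every survivor moves fewer than $a/2$ points.

The identity survives, so there is a survivor $\tau$ that moves the
largest number of points. Let $A_1$ be the set of these points. Then
$\tau(A_1)=A_1$, and we use the restriction of $\chi$ to
$A\setminus A_1$ for both colourings. Clearly $\tau$ satisfies the
stated conditions. Suppose that $\pi$ also satisfies them. Then $\pi$
survives and moves every point of $A_1$. By the choice of $\tau$, it
moves no other point. Hence $\pi=\tau$.
\end{proof}

\begin{lemma}\label{colour}
Let $\cS$ be a nonempty $T$-structured family of bijections $A\to A'$,
where $a=|A|\ge1$, and let $c_\pi\in\F\setminus\{0\}$ for each
$\pi\in\cS$. Put $K=\kappa(\lfloor\log a\rfloor+1)$. Then there are
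colourings $\chi:A\to[K]$ and $\chi':A'\to[K]$ such that
\[
\sum_{\pi\in\cS:\ \chi'\circ\pi=\chi}c_\pi\ne0.
\]
\end{lemma}

\begin{proof}
We use induction on $a$. Apply Lemma~\ref{halving}, and put
$A_1'=\tau(A_1)$. For each bijection $\rho:A_1\to A_1'$, let $c'_\rho$
be the sum of $c_\pi$ over those $\pi\in\cS$ that extend $\rho$ and
preserve colours outside $A_1$. For $\rho=\tau|_{A_1}$, this sum is
$c_\tau\neq0$. If $A_1$ is empty, we are done.

Otherwise, the bijections $\rho$ with $c'_\rho\ne0$ form a nonempty
$T$-structured family. Since $|A_1|<a/2$, the induction hypothesis
colours $A_1$ and $A_1'$ with at most $\kappa\lfloor\log a\rfloor$
colours. Take these colours to be disjoint from $[\kappa]$. Every $\pi$
that preserves the combined colouring then maps $A_1$ onto $A_1'$. So
the required sum equals the sum of $c'_\rho$ over the colour-preserving
$\rho$, which is nonzero.
\end{proof}

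\subsection{The identity testing algorithm}

\begin{theorem}\label{multi}
Let $f$ be a nonzero polynomial of degree at most $d$, where $d\ge2$,
computed by a multilinear circuit of size $s\geq 2$ over any field. Then
$f$ is nonzero on some tuple of $0$-$1$ matrices of dimension
$O(\log s\log d)$.
\end{theorem}

\begin{proof}
If $f$ has a nonzero constant term, set all variables to zero.
Otherwise, choose a monomial of least degree, and rename its variables
$x_1,\ldots,x_e$. Here $1\le e\le\min(d,s)$. Set all other variables to
zero. By the choice of $e$, every remaining monomial contains each of
$x_1,\ldots,x_e$ exactly once. Write the remaining polynomial as
$\sum_wc_ww$.

Lemmas~\ref{structure} and~\ref{colour} give colourings
$\chi,\chi':\{0,\ldots,e\}\to[K]$, with $K=O(\log s\log d)$, such that
the sum of $c_w$ over the words with $\chi'\circ\pi_w=\chi$ is nonzero.
Consider the automaton with states $[K]$, initial state $\chi(0)$ and
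final state $\chi'(0)$, in which $x_i$ labels a single transition, from
$\chi'(i)$ to $\chi(i)$. Let $X_i$ be the transition matrix of $x_i$.

The automaton accepts $w=x_{i_1}\cdots x_{i_e}$ exactly when
\[
\chi(0)=\chi'(i_1),\quad\chi(i_1)=\chi'(i_2),\quad\ldots,\quad
\chi(i_e)=\chi'(0),
\]
that is, when $\chi'\circ\pi_w=\chi$. So the $(\chi(0),\chi'(0))$ entry
of $f(X_1,\ldots,X_e,0,\ldots,0)$ is the nonzero sum above.
\end{proof}

The test is now immediate. Choose matrices of dimension
$O(\log s\log d)$ with entries drawn independently from a set of $2d$
elements of $\F$, or of an extension of $\F$, and query $f$ once. If
$f\neq0$, then by Theorem~\ref{multi} some entry of the answer is a
nonzero polynomial of degree at most $d$ in the chosen elements. By the
Schwartz--Zippel lemma, the answer is nonzero with probability at least
$1/2$.

A multilinear circuit of size $s$ has degree at most $s$. We therefore
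also obtain a lower bound, which stands in contrast to
Theorem~\ref{main}.

\begin{corollary}
Every multilinear circuit computing an identity of $M_k$ has size
$2^{\Omega(\sqrt k)}$. If the identity has degree $k^{O(1)}$, the size
is $2^{\Omega(k/\log k)}$.
\end{corollary}

\end{document}
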